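\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}

\begin{document}

\title{\bf A Rodin-Sullivan theorem for Thurston's sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fill a bounded Lipschitz domain of $\R^3$ with a fine sphere packing, replace the boundary spheres by horospheres, and choose hyperbolic radii for the other spheres so that the combinatorial scalar curvature vanishes. We prove that such radii exist, and that every choice of them converges, at a power rate, to the complete conformal metric of scalar curvature $-6$ on the domain. This is a 3-dimensional counterpart of Thurston's conjecture on circle packings and the Riemann mapping. It holds for all packings with comparable radii that satisfy the angle condition of He-Xu uniformly, and for the tangential face-centered cubic packing with its octahedral holes filled. A version holds on every bounded domain. The proof rests on a comparison principle for the combinatorial scalar curvature that needs no sign condition on the combinatorial Ricci curvature.
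\end{abstract}

\section{Introduction}

Circle packings owe their place in conformal geometry to two ideas of Thurston. The first is the existence and rigidity theorem of \cite{T}. The second is his conjecture, proved by Rodin-Sullivan \cite{RS}, that circle packings approximate the Riemann mapping. One fills a simply connected plane domain with a fine hexagonal packing, and packs the same triangulation again in the hyperbolic disc, with horocycles at the boundary. The new hyperbolic radius of a circle, divided by its old Euclidean radius, then tends to the density of the Poincar\'e metric of the domain \cite{H}. He-Schramm \cite{HS} extended the convergence to arbitrary combinatorics.

In dimension three, Cooper-Rivin \cite{CR} proposed tangential sphere packings as a model of a conformal class. Glickenstein \cite{G2} defined a scalar curvature for more general discrete conformal structures. Xu \cite{X} proved global rigidity in the tangential case. He-Xu \cite{HX} and He-Xu-Zheng \cite{HXZ} proved local rigidity theorems for Thurston's sphere packings, in which neighboring spheres meet at prescribed angles. Existence of tangential packings was studied in \cite{GH,GJS}, and packings with horospheres in \cite{HHL}.

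All these results concern a fixed triangulation. They leave open whether solving the discrete curvature equation on finer and finer packings recovers smooth conformal geometry. The closest results we know are the theorem of Cheeger-M\"uller-Schrader \cite{CMS}, on the curvature of triangulations that approximate a metric given in advance, and the theorem of Bou-Rabee-Gwynne \cite{BG} on the linear Laplace equation.

By Liouville's theorem there is no Riemann mapping in $\R^3$. The Poincar\'e metric does have an analogue, found by Loewner-Nirenberg \cite{LN}. We prove that Thurston's procedure converges to it.

\begin{definition}
A \emph{sphere packing} $P$ in $\R^3$ consists of a finite, pure, 3-dimensional geometric simplicial complex with vertices $x_i$, $i\in V$, radii $\rho_i>0$, and a weight $\Phi:E\to[0,\frac\pi2]$ on the edges such that
$$|x_i-x_j|^2=\rho_i^2+\rho_j^2+2\rho_i\rho_j\eta_{ij},\qquad \eta_{ij}=\cos\Phi_{ij}.$$
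Its \emph{carrier} $|P|$ is the union of the tetrahedra. A vertex is an \emph{interior} vertex if it lies in the interior of $|P|$, and a \emph{boundary} vertex otherwise. We call $P$ \emph{$(\eps,M)$-regular} if $\eps/M\le\rho_i\le\eps$ for all $i$ and one of the following holds.
\begin{description}
\item[(A)] $\Phi_{ij}+\Phi_{jl}+\Phi_{il}\ge\pi+1/M$ for every triangle $\{ijl\}$.
\item[(B)] $\Phi\equiv0$ and, up to similarity, $P$ is part of the face-centered cubic packing of unit spheres with a sphere of radius $\sqrt2-1$ in each octahedral hole.
\end{description}
\end{definition}

Condition (A) is a uniform version of the angle condition of \cite{HX}. For an example, take the Delaunay triangulation of the body-centered cubic lattice with minimal distance $1$, and radii $2/3$. The cosines on each triangle are $\frac18,\frac18,\frac12$, so (A) survives independent small perturbations of all centers and radii. The packing in (B) triangulates space by tetrahedra of mutually tangent spheres (see \cite{F}), and plays the role of the hexagonal packing.

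\begin{definition}[\cite{G2,HX,HXZ}]
A \emph{hyperbolic sphere packing metric} on $P$ is a map $r:V\to(0,+\infty]$. It assigns to the edges the hyperbolic lengths given by
$$\cosh l_{ij}=\cosh r_i\cosh r_j+\eta_{ij}\sinh r_i\sinh r_j .$$
A vertex with $r_j=+\infty$ is ideal and carries a horosphere. For an interior vertex $i$ of finite radius, the \emph{combinatorial Ricci curvature} $K_{ij}$ is $2\pi$ minus the sum of the dihedral angles along $\{ij\}$, and the \emph{combinatorial scalar curvature} is
$$K_i=\sum_{j\sim i}K_{ij}\cos\tau_{ij}.$$
Here $\tau_{ij}$ is the angle opposite to $r_j$ in the triangle with sides $r_i,r_j,l_{ij}$.
\end{definition}

Under (A), every tetrahedron with a finite vertex is nondegenerate for every $r$. Under (B), $K_i$ is the Cooper-Rivin curvature, that is, $4\pi$ minus the sum of the solid angles at $i$. In that case we extend the solid angles continuously to degenerate tetrahedra by the values $0$ and $2\pi$, as in \cite{X,GH}; see (\ref{alpha}).

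\begin{definition}
A \emph{maximal packing} of $P$ is a hyperbolic sphere packing metric with $r_i=+\infty$ at all boundary vertices, and with $r_i<+\infty$ and $K_i=0$ at all interior vertices.
\end{definition}

This notion depends only on the abstract triangulation and the weight. The name is borrowed from the planar theory.

\begin{theorem}\label{existence}
Let $\Omega\subset\R^3$ be a bounded domain and $M\ge1$. If $\eps$ is small enough, every $(\eps,M)$-regular packing with carrier in $\Omega$ has a maximal packing.
\end{theorem}

The metric $e^{2g}|dx|^2$ has scalar curvature $-6$ exactly when
\begin{equation}\label{LN}
\N(g):=3e^{2g}-2\Delta g-|\nabla g|^2=0 .
\end{equation}
By \cite{LN}, this equation has a largest solution $U_\Omega$ on every bounded domain. It gives the Poincar\'e metric when $\Omega$ is a ball, and $U_{\Omega'}$ decreases locally uniformly to $U_\Omega$ when smooth domains $\Omega'$ exhaust $\Omega$. The metric $e^{2U_\Omega}|dx|^2$ is the \emph{Loewner-Nirenberg metric}.

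Write $d(x)=\operatorname{dist}(x,\partial\Omega)$ for $x\in\Omega$. We say that $\Omega$ has \emph{thick complement} if there is $b>0$ such that $B(y,t)\setminus\Omega$ contains a ball of radius $bt$ for all $y\in\partial\Omega$ and $0<t\le\operatorname{diam}\Omega$. Bounded Lipschitz domains have this property. It implies that the Loewner-Nirenberg metric is complete. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\theta\in(0,\frac15)$ with the following property. Let $\Omega\subset\R^3$ be a bounded domain with thick complement and $M\ge1$. Then there are $C,\gamma,\eps_0>0$ such that, whenever $\eps\le\eps_0$, $s\ge\eps^\theta$ and $P$ is an $(\eps,M)$-regular packing with
$$\{d\ge s/2\}\subset\operatorname{int}|P|,\qquad |P|\subset\Omega,$$
every maximal packing $r$ of $P$ satisfies
$$\Big|\log\frac{r_i}{\rho_i}-U_\Omega(x_i)\Big|\le C\Big(\frac{s}{d(x_i)}\Big)^{\gamma}\qquad\text{if } d(x_i)\ge2s .$$
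\end{theorem}

In the setting of Rodin-Sullivan, $P$ consists of those tetrahedra of a rescaled packing of $\R^3$ that lie in $\Omega$. One can then take $s=\eps^\theta$, and the error on compact sets is $O(\eps^{\gamma\theta})$. No assumption on $\partial\Omega$ is needed if the carriers keep slightly away from it.

\begin{theorem}\label{general}
Let $\Omega\subset\R^3$ be any bounded domain. Let $P_n$ be $(\eps_n,M)$-regular packings with $\eps_n\to0$ and $|P_n|\subset\{d\ge\eps_n^\theta\}$, such that each compact subset of $\Omega$ lies in $|P_n|$ for large $n$. Then, for any choice of maximal packings, $\log(r_i/\rho_i)-U_\Omega(x_i)\to0$ uniformly on compact subsets of $\Omega$.
\end{theorem}

\begin{remark}
On compact sets, the convergence of the radii gives $l_{ij}=(1+o(1))e^{U_\Omega(x_i)}|x_i-x_j|$. So the tetrahedra there are eventually nondegenerate, also under (B), and the piecewise hyperbolic metrics converge to the Loewner-Nirenberg metric. We do not prove that the maximal packing is unique, but the estimates apply to all of them. Packings outside (A) and (B) are not treated.
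\end{remark}

We trap a maximal packing between discrete barriers. This strategy is used for circle patterns in \cite{BS,B} and for monotone numerical schemes in \cite{BaS}. Two obstacles have to be overcome here.

The first is that $K_i$ need not be monotone in the neighboring radii. Its derivative contains a multiple of $K_{ij}\sin^2\Phi_{ij}$, which is why the rigidity theorems for $K_i$ in \cite{HX,HXZ} assume a sign for this quantity. We have no such information on a maximal packing. Theorem \ref{comparison} shows that an arbitrary metric can nevertheless be compared with a nearly flat one.

The second is that, on an irregular packing, $K_i$ does not approximate the scalar curvature vertex by vertex. We correct smooth barriers by solving a linear equation, in the spirit of Evans' perturbed test functions \cite{E}, using the flux estimate of finite volume methods \cite{EGH}. M\"obius geometry then identifies the nonlinear terms.

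Section \ref{sec2} proves the comparison principle on the star of a vertex. Section \ref{sec3} constructs the barriers. Section \ref{sec4} proves Theorems \ref{existence}, \ref{main} and \ref{general}. The computations for case (B) are in the Appendix.

\section{Sphere packing metrics on the star of a vertex}\label{sec2}

From now on $P$ is $(\eps,M)$-regular with $|P|\subset\Omega$. Positive constants $c,C$ depend only on $M$ and $\Omega$, and $\eps$ is small in terms of these.

\subsection{Variation of the dihedral angles}

Fix an interior vertex $i$. The letters $j,l,m$ denote neighbors of $i$, and $j\sim l$ means that $\{ijl\}$ is a triangle. For Euclidean radii put $k_j=r_i/r_j$. For hyperbolic radii put
\begin{equation}\label{k}
k_j=\sinh r_i\coth r_j+\eta_{ij}(\cosh r_i-1).
\end{equation}
This is the ratio of the Euclidean radii seen in the Poincar\'e ball centered at $i$.

Let $a_j=k_j+\eta_{ij}$. Let $y_j$ be the tangent vector at $i$ along $\{ij\}$, of length $l_{ij}/r_j$ in the Euclidean case and $\sinh l_{ij}/\sinh r_j$ in the hyperbolic case. In both geometries the cosine law gives
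\begin{equation}\label{gram}
\begin{gathered}
|y_j|^2=a_j^2+1-\eta_{ij}^2,\qquad
\langle y_j,y_l\rangle=a_ja_l-\eta_{jl}-\eta_{ij}\eta_{il},\\
c_j:=\cos\tau_{ij}=a_j/|y_j| .
\end{gathered}
\end{equation}
These formulas extend to $r_j=+\infty$. A tetrahedron $\{ijlm\}$ is nondegenerate exactly when the matrix of inner products in (\ref{gram}) is positive definite. Hence nondegeneracy, $K_{ij}$ and $K_i$ depend only on $k=(k_j)$, in the same way in both geometries. We may therefore compute in Euclidean geometry with $r_i=1$.

The packing $P$ itself corresponds to $k^0_j=\rho_i/\rho_j$, and $K_{ij}(k^0)=0$ for all $j$. Let $\gamma_{jl}$ be the angle between $y_j$ and $y_l$. By (\ref{gram}), $c_j$ is a nondecreasing function of $k_j$ alone, and
\begin{equation}\label{cos}
\cos\gamma_{jl}\le c_jc_l .
\end{equation}

We use the following facts from \cite[Sections 2 and 3]{HX}. For a tetrahedron $\sigma=\{ijlm\}$, let $G$ be the $4\times4$ matrix with diagonal entries $1$ and off-diagonal entries $-\eta$. Put
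$$\kappa=(1,k_j,k_l,k_m),\qquad h=\operatorname{adj}(G)\kappa,\qquad Q=\kappa\cdot h .$$
The tetrahedron is nondegenerate if and only if $Q>0$, and $Q$ is the Gram determinant of $y_j,y_l,y_m$. The \emph{center} of a simplex is the point of its affine span that has equal power with respect to its spheres. The signed distance from the center of $\sigma$ to the face $\{ijl\}$, counted positively toward $m$, is
\begin{equation}\label{H}
H^\sigma_{jl}=\frac{h_m}{\sqrt Q\,|y_j\times y_l|}.
\end{equation}
The signed distance from the center of $\{ijl\}$ to the edge $\{il\}$ is $(c_j-c_l\cos\gamma_{jl})/\sin\gamma_{jl}$.

Under (A), the entries of $\operatorname{adj}(G)$ are nonnegative and its diagonal entries are positive. So $Q>0$ for all $k\ge0$, and $H^\sigma_{jl}>0$ for all $k>0$. In particular, the angles extend continuously to $k\ge0$. Also $\Phi_{ij}\ge1/M$, so $c_j<1$. Under (B), each entry of $h$ is $4(\sum\kappa-2\kappa_m)$, which is positive at $k^0$ because $1+\sqrt2<3$.

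Thus in both cases every simplex of $P$ contains its center in its relative interior. After rescaling, the tetrahedra lie in a compact family of nondegenerate tetrahedra. So the vertex degrees are bounded, and the rescaled stars also lie in a compact family.

The centers define a subdivision of barycentric type, and hence a dual cell $C_i$ around $x_i$. The face of $C_i$ dual to $\{ij\}$ is perpendicular to this edge. Let $l^*_{ij}$ be its area, and put $w_{ij}=l^*_{ij}/|x_i-x_j|$. By compactness,
\begin{equation}\label{sizes}
c\eps\le w_{ij}\le C\eps,\qquad c\eps^3\le|C_i|\le C\eps^3 .
\end{equation}

The next lemma is a version of Glickenstein's variational formula \cite{G2} with arbitrary coefficients.

\begin{lemma}\label{variation}
Let $\beta_j$ be the dihedral angle along $\{ij\}$ of a nondegenerate tetrahedron $\sigma\ni i$. For any numbers $W_j$ and any $l\in\sigma\setminus\{i\}$,
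$$\sum_{j\in\sigma\setminus\{i\}}W_j\frac{\partial\beta_j}{\partial k_l}
=-\sum_{j\in\sigma\setminus\{i,l\}}\frac{H^\sigma_{jl}}{|y_l|\sin\gamma_{jl}}\,(W_j-W_l\cos\gamma_{jl}).$$
\end{lemma}

\begin{proof}
Let $\sigma=\{ijlm\}$, place $i$ at the origin, and let $z$ be the center. Equality of the powers says that $\langle z,y_j\rangle=a_j$ for each of the three neighbors. By (\ref{gram}), increasing $k_l$ is therefore realized to first order by moving $y_l$ with velocity $z$, while $y_j$ and $y_m$ stay fixed.

The vector $y_l$ is at distance $|y_l|\sin\gamma_{jl}$ from the axis $\R y_j$. Its velocity has component $H^\sigma_{jl}$ along the inner normal of $\{ijl\}$. Hence
$$\frac{\partial\beta_j}{\partial k_l}=-\frac{H^\sigma_{jl}}{|y_l|\sin\gamma_{jl}},$$
and likewise for $\beta_m$. Since $\gamma_{jm}$ is fixed, differentiating the spherical cosine law for angles gives $d\beta_l=-\cos\gamma_{jl}\,d\beta_j-\cos\gamma_{ml}\,d\beta_m$. The formula follows.
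\end{proof}

Let $H_{jl}$ be the sum of $H^\sigma_{jl}$ over the two tetrahedra containing $\{ijl\}$. Summing over the star gives
\begin{equation}\label{star}
\sum_jW_j\frac{\partial K_{ij}}{\partial k_l}
=\sum_{j\sim l}\frac{H_{jl}}{|y_l|\sin\gamma_{jl}}\,(W_j-W_l\cos\gamma_{jl}).
\end{equation}
Take $k=k^0$ and $W_j=c_j$. In the normalization $r_i=1$, the right side is $2l^*_{il}/|y_l|$. Since all $K_{ij}(k^0)$ vanish, restoring the scale gives
\begin{equation}\label{linear}
k^0_l\,\frac{\partial K_i}{\partial k_l}(k^0)=\frac{2w_{il}}{\rho_i}\ge c .
\end{equation}

\subsection{The comparison principle}

Inequalities between vectors are componentwise, and $|\cdot|$ is the maximum norm on them.

\begin{theorem}\label{comparison}
There is $\delta_0=\delta_0(M)>0$ such that the following hold for all positive vectors $k\ne\bar k$ with $\delta:=|\bar k-k^0|\le\delta_0$.
\begin{description}
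\item[(1)] If $K_i(\bar k)\ge0$ and $k\ge\bar k$, then $K_i(k)>0$.
\item[(2)] If $K_i(\bar k)\le0$, $k\le\bar k$ and $\min_jk_j\ge\delta^{3/2}$, then $K_i(k)<0$.
\end{description}
\end{theorem}

By (\ref{linear}) and compactness, there is a box $\mathcal B=\{|k-k^0|\le\delta_1\}$, with $\delta_1=\delta_1(M)$, on which all partial derivatives of $K_i$ are positive. We take $\delta_0\le\delta_1/2$. Both statements then hold for $k\in\mathcal B$. We treat the remaining $k$ under (A) here, and under (B) in the Appendix. The lower bound on $k_j$ in (2) is needed only under (B).

\begin{proof}[Proof of Theorem \ref{comparison} under (A)]
(1) Fix $W_j=c_j(k)$ and move along the segment from $\bar k$ to $k$. At each point of the segment, $c_j\le W_j\le1$. By (\ref{cos}),
$$W_j-W_l\cos\gamma_{jl}\ge c_j(1-c_l)>0 .$$
So (\ref{star}) shows that $\sum_jW_jK_{ij}$ increases along the segment. Its initial value is at least $-C\delta$, and its final value is $K_i(k)$. Within $\mathcal B$ its partial derivatives are at least $c$, and the segment travels a distance at least $\delta_1/2$ there. Thus $K_i(k)\ge c\delta_1/2-C\delta$, which is positive if $\delta_0$ is small.

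(2) Formula (\ref{star}) has two consequences, valid at all positive vectors. First, for $l\ne j$,
\begin{equation}\label{off}
\frac{\partial K_{ij}}{\partial k_l}\ge0,\quad\text{with strict inequality if } j\sim l .
\end{equation}
Second, taking $W_j=c_j$ and using (\ref{cos}),
\begin{equation}\label{diag}
\frac{\partial K_i}{\partial k_l}>K_{il}\,\frac{dc_l}{dk_l}.
\end{equation}

Suppose that $K_i(k)\ge0$. Let $k'$ maximize $K_i$ on the box $[k,\bar k]$. Since $K_i(k)\ge0\ge K_i(\bar k)$, we have $K_i(k')\ge0$, and we may choose $k'\ne\bar k$.

If $k'_l<\bar k_l$, then $\partial K_i/\partial k_l\le0$ at $k'$. By (\ref{diag}), this forces $K_{il}(k')<0$. It follows that $k'\notin\mathcal B$. It also follows that $k'_j=\bar k_j$ for some $j$, since otherwise $K_i(k')<0$.

Assume that this happens for a sequence of stars with $\delta\to0$. After passing to a subsequence, the stars have the same combinatorics and converge, and $k'\to k^*$ with $0\le k^*\le k^0$ and $K_i(k^*)\ge0$. The set $J=\{j:k^*_j=k^0_j\}$ is nonempty, and so is its complement.

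For $l\notin J$ we have $k'_l<\bar k_l$ eventually, so $K_{il}(k^*)\le0$. For $j\in J$, (\ref{off}) gives $K_{ij}(k^*)\le K_{ij}(k^0)=0$, with strict inequality if $j\sim l$ for some $l\notin J$. Such a pair $j,l$ exists because the link of $i$ is connected. Since $c_j(k^*)>0$ for $j\in J$, we get $K_i(k^*)<0$, a contradiction.
\end{proof}

It is convenient to describe a hyperbolic metric by
$$v_j=\rho_j\coth r_j .$$
Then $v_j\ge\rho_j$, with equality for horospheres. Formula (\ref{k}) becomes
\begin{equation}\label{kv}
k_j+\eta_{ij}=\cosh r_i\Big(k^0_j\frac{v_j}{v_i}+\eta_{ij}\Big),\qquad
\cosh r_i=\Big(1-\frac{\rho_i^2}{v_i^2}\Big)^{-1/2},
\end{equation}
and $k_j\ge\sinh r_i\ge\rho_i/v_i$. Let $v,\bar v$ be two metrics on the star of $i$. We say that $v/\bar v$ has a local maximum at $i$ if $v_j/\bar v_j\le v_i/\bar v_i$ for all $j\sim i$. By (\ref{kv}),
\begin{equation}\label{touch}
\begin{aligned}
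&k<\bar k\quad\text{if $v/\bar v$ has a local maximum $>1$ at $i$,}\\
&k>\bar k\quad\text{if $v/\bar v$ has a local minimum $<1$ at $i$.}
\end{aligned}
\end{equation}

\section{Discrete Laplacian and barriers}\label{sec3}

\subsection{Exact solutions}

At an interior vertex, the discrete Laplacian of \cite{G2} is
$$(\triangle f)_i=\sum_{j\sim i}w_{ij}(f_j-f_i).$$
Call $p(x)=A|x|^2+B\cdot x+D$ a \emph{model function} if $|\nabla p|^2-4Ap\equiv1$. Then $p^{-2}|dx|^2$ is the hyperbolic metric on $\{p>0\}$, which is a ball, a half-space or the exterior of a ball. Put
$$\hat p_j=p(x_j)-A\rho_j^2 .$$

\begin{lemma}\label{exact}
Let $p$ be a model function and $i$ an interior vertex. Then $(\triangle\hat p)_i=6A|C_i|$. Moreover, there is $\lambda_0=\lambda_0(M)>0$ such that, if $p(x_i)>0$ and
$$\lambda:=\eps\,\frac{1+|\nabla p(x_i)|}{p(x_i)}\le\lambda_0,$$
then $v=\hat p$ is a metric on the star of $i$ with $|k-k^0|\le C\lambda\le\delta_0$ and $K_i=0$.
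\end{lemma}

\begin{proof}
Let $d_{ij}$ be the distance from $x_i$ to the face of $C_i$ dual to $\{ij\}$. Then
$$\hat p_j-\hat p_i=\nabla p(x_i)\cdot(x_j-x_i)+2A\,d_{ij}|x_j-x_i| .$$
The divergence theorem on $C_i$ gives $\sum_jw_{ij}(x_j-x_i)=0$ and $\sum_jl^*_{ij}d_{ij}=3|C_i|$. This proves the first claim.

We have $|A|\eps^2\le\lambda^2p(x_i)$. So $p=(1+O(\lambda))p(x_i)$ on the spheres of the star, and (\ref{kv}) gives the bound on $k-k^0$. These spheres lie in $\{p>0\}$. Integrating $1/p$ along a diameter shows that their hyperbolic radii satisfy $\rho_j\coth r_j=\hat p_j$. Their intersection angles are still $\Phi$, so the tetrahedra of the metric $\hat p$ are those spanned by the hyperbolic centers.

The hyperbolic centers lie within $O(\lambda\eps)$ of the Euclidean ones. For small $\lambda$, the tetrahedra therefore keep their orientations and wind once around each edge $\{ij\}$. Hence all $K_{ij}$ vanish.
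\end{proof}

\subsection{Approximate solutions}

For a set $I$ of interior vertices, let $\partial I$ be the set of their neighbors that are not in $I$. Call a function $g$ \emph{tame on $I$} if it is of class $C^3$ on the closed stars of the vertices in $I$ and satisfies there
$$e^{|g|},\ |Dg|,\ |D^2g|,\ |D^3g|\le\eps^{-4\theta}.$$
The next proposition fixes the constant $\theta$.

\begin{proposition}\label{barrier}
Suppose that $\theta$ is a small enough absolute constant and $g$ is tame on $I$. Then there is a metric $\bar v$ on $I\cup\partial I$ with $|\log\bar v_j+g(x_j)|\le\eps$ such that, at each $i\in I$,
$$|\bar k-k^0|\le\eps^{3/4},\qquad
\Big|\frac{\rho_i}{|C_i|}K_i(\bar v)-\N(g)(x_i)\Big|<\eps^{1/4}.$$
\end{proposition}

\begin{proof}
In this proof, $O(\cdot)$ hides a factor $C\eps^{-N\theta}$, where $N$ is an absolute constant. All such factors come from products of boundedly many of the quantities in the definition of tameness. We choose $\theta$ with $N\theta<1/12$. Put $f=e^{-g}$.

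\emph{Step 1: the correction.} The face of $C_i$ dual to $\{ij\}$ is perpendicular to the edge. By Taylor's formula, the flux of $\nabla f$ through it can be written as
$$w_{ij}\big(f(x_j)-f(x_i)+F_{ij}\big),\qquad F_{ij}=-F_{ji}=O(\eps^2).$$
Let $\chi$ vanish outside $I$ and solve the negative definite linear system
$$(\triangle\chi)_i-\eps^2\chi_i=\sum_{j\sim i}w_{ij}F_{ij},\qquad i\in I .$$
For $\bar v_j=f(x_j)+\chi_j$, the divergence theorem gives
\begin{equation}\label{flux}
(\triangle\bar v)_i=\int_{C_i}\Delta f+\eps^2\chi_i .
\end{equation}

To estimate $\chi$, write $\chi_j^{17}-\chi_i^{17}=m_{ij}(\chi_j-\chi_i)$, where $0\le m_{ij}\le17(\chi_i^{16}+\chi_j^{16})$. Multiply the equation by $\chi_i^{17}$ and sum by parts. With sums over the edges that meet $I$,
$$\eps^2\sum_i\chi_i^{18}
=\sum_{\{ij\}}w_{ij}m_{ij}(\chi_j-\chi_i)\big(F_{ij}-(\chi_j-\chi_i)\big)
\le\frac14\sum_{\{ij\}}w_{ij}m_{ij}F_{ij}^2 .$$
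By (\ref{sizes}), the last sum is $O(\eps^5)\sum_i\chi_i^{16}$, and $|I|\le C\eps^{-3}$. H\"older's inequality now gives
$$\max_i\chi_i^2\le\Big(\sum_i\chi_i^{18}\Big)^{1/9}=O(\eps^3)\,|I|^{1/9}=O(\eps^{8/3}).$$
So $\chi=O(\eps^{4/3})$. This proves the bound on $\log\bar v_j+g(x_j)$. By (\ref{kv}), it also gives $\bar k-k^0=O(\eps)$.

\emph{Step 2: the curvature.} Fix $i\in I$. Let $p$ be the model function with the same value and gradient as $f$ at $x_i$. Its leading coefficient is $A=(|\nabla f|^2-1)/(4f)$, evaluated at $x_i$. By Lemma \ref{exact}, $K_i(\hat p)=0$. On the star of $i$, the difference $e=\bar v-\hat p$ is $O(\eps^{4/3})$.

On the segment from $\hat p$ to $\bar v$, all coordinates equal $f(x_i)+O(\eps)$. The function $K_i(k)$ has uniformly bounded second derivatives near $k^0$. Hence (\ref{linear}) and (\ref{kv}) give, on this segment,
$$\frac{\partial K_i}{\partial v_j}=\frac{2w_{ij}}{\rho_if(x_i)}+O(\eps),\qquad
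\frac{\partial K_i}{\partial v_i}=-\sum_{j\sim i}\frac{2w_{ij}}{\rho_if(x_i)}+O(\eps).$$
Integrating along the segment, we obtain
$$K_i(\bar v)=\frac{2(\triangle e)_i}{\rho_if(x_i)}+O(\eps^{7/3}).$$
By (\ref{flux}) and Lemma \ref{exact},
$$(\triangle e)_i=|C_i|\big(\Delta f(x_i)-6A\big)+O(\eps^{10/3}).$$
Finally, substituting $f=e^{-g}$ gives $\Delta f-6A=\frac12f\,\N(g)$ at $x_i$. Therefore
$$\frac{\rho_i}{|C_i|}K_i(\bar v)=\N(g)(x_i)+O(\eps^{1/3}),$$
and the proposition follows from the choice of $\theta$.
\end{proof}

\section{Convergence of Thurston's sphere packings}\label{sec4}

\subsection{Existence and comparison}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $x^1$ be the first coordinate and $t_0=1-\inf_\Omega x^1$. For $t\ge t_0$, consider the model function $p^t=x^1+t$, which is at least $1$ on $\Omega$. We claim that, for an interior vertex $i$,
\begin{equation}\label{half}
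v\le2\hat p^t\ \text{ and }\ v_i=2\hat p^t_i\quad\Longrightarrow\quad K_i(v)<0 .
\end{equation}
Indeed, Lemma \ref{exact} applies with $\lambda=2\eps/p^t(x_i)\le2\eps$. Also $k_j\ge\rho_i/v_i\ge\lambda/(4M)\ge(C\lambda)^{3/2}$ for small $\eps$. So (\ref{half}) follows from (\ref{touch}) and Theorem \ref{comparison}(2).

Next, fix $R$ with $\sinh R>M$. If $r_i=R$, then $k>k^0$. By Theorem \ref{comparison}(1) with $\bar k=k^0$, we get $K_i>0$.

Put horospheres at the boundary vertices, and let the interior coordinates range over the box
$$\rho_i\coth R\le v_i\le2\hat p^{t_0}_i .$$
Each $K_i$ is continuous on this box and has opposite signs on the two faces where $v_i$ is extremal. By the Poincar\'e-Miranda theorem, the $K_i$ have a common zero.
\end{proof}

Now let $v$ be any maximal packing, and let $t\ge t_0$ be minimal with $v\le2\hat p^t$. If $t>t_0$, equality holds at some vertex. This vertex is interior, since $v_j=\rho_j<2$ at boundary vertices. That contradicts (\ref{half}). Hence $v\le2(1+\operatorname{diam}\Omega)$, and at every interior vertex
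\begin{equation}\label{lower}
\min_jk_j\ge c\eps\ge(\eps^{3/4})^{3/2}.
\end{equation}
So the side condition in Theorem \ref{comparison}(2) holds whenever $|\bar k-k^0|\le\eps^{3/4}$. Put
$$u_i=-\log v_i=\log\frac{\tanh r_i}{\rho_i}.$$

\begin{proposition}\label{maxprinciple}
Let $v$ be a maximal packing and let $g$ be tame on $I$.
\begin{description}
\item[(1)] If $\N(g)\ge\eps^{1/4}$ on $I$ and $u\le g$ on $\partial I$, then $u\le g+2\eps$ on $I$.
\item[(2)] If $\N(g)\le-\eps^{1/4}$ on $I$ and $u\ge g$ on $\partial I$, then $u\ge g-2\eps$ on $I$.
\end{description}
\end{proposition}

\begin{proof}
Take $\bar v$ from Proposition \ref{barrier}. In case (1), $K_i(\bar v)>0$ on $I$ and $v/\bar v\ge e^{-\eps}$ on $\partial I$. Suppose that the minimum of $v/\bar v$ on $I\cup\partial I$ is smaller than $e^{-\eps}$. Then it is attained at some $i\in I$, and (\ref{touch}) and Theorem \ref{comparison}(1) give $K_i(v)>0$, which is false. So $v\ge e^{-\eps}\bar v$, which proves (1). Case (2) follows in the same way from (\ref{lower}) and Theorem \ref{comparison}(2).
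\end{proof}

\subsection{Proof of the convergence theorems}

Write $U=U_\Omega$. Comparison with inscribed balls and with a ball containing $\Omega$ gives $c\le e^U\le2/d$. The function $\phi=e^{U/2}$ satisfies $\Delta\phi=\frac34e^{2U}\phi$, with a coefficient at most $3/d^2$. So Harnack's inequality and interior estimates give
\begin{equation}\label{derivatives}
|D^nU|\le Cd^{-n},\qquad n=1,2,3 .
\end{equation}
This holds on every bounded domain.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: bounds up to a constant.} We show that
\begin{equation}\label{crude}
|U+\log d|\le C\ \text{ on }\Omega,\qquad |u_j-U(x_j)|\le C_1\ \text{ if } d(x_j)\ge s .
\end{equation}

Fix $y\in\Omega$. Since the complement is thick, there is a ball $B(y',2a)$ disjoint from $\Omega$ with $2a=b\,d(y)$ and $|y'-y|\le2d(y)$. The model function
$$p(x)=\frac{|x-y'|^2-a^2}{2a}$$
is at least $3a/2$ on $\Omega$, and $p(y)\le Cd(y)$. Since $-\log p$ solves (\ref{LN}) on $\Omega$, we have $U\ge-\log p$. Together with $e^U\le2/d$, this gives the first inequality in (\ref{crude}).

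Now let $y=x_j$ with $d(y)\ge s$. At every interior vertex, Lemma \ref{exact} applies to $p$ with $\lambda\le2\eps/a\le C\eps^{1-\theta}$. So the metric $\hat p$ has $K_i=0$ and $|k-k^0|\le\eps^{3/4}$. At boundary vertices, $v\le\eps<\hat p$. By (\ref{touch}), (\ref{lower}) and Theorem \ref{comparison}(2), the maximum of $v/\hat p$ is at most $1$. Thus $v_j\le Cd(y)$.

For the opposite bound, let $R=d(y)/2$. The ball $B(y,R)$ lies in the interior of $|P|$. Use the model function
$$p(x)=\frac{R^2-|x-y|^2}{2R}.$$
Suppose that the maximum of $\hat p/v$ over all vertices exceeds a constant $L>1$, and let it be attained at $i$. Then $\hat p_i\ge L\rho_i$, so $p(x_i)\ge(L-1)\rho_i$. Therefore $x_i\in B(y,R)$, the vertex $i$ is interior, and $\lambda\le2M/(L-1)$. For large $L=L(M)$, Lemma \ref{exact}, (\ref{touch}) and Theorem \ref{comparison}(1) give $K_i(v)>0$, which is false. Hence $v_j\ge\hat p_j/L\ge d(y)/(4L)$. This proves (\ref{crude}).

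\emph{Step 2: the barriers.} Let $I$ be the set of vertices with $d\ge2s$. They are interior, and their stars lie in $\{d\ge s\}$. For $0<\gamma\le1$ put
$$\psi=C_2\,(se^{U})^\gamma .$$
By (\ref{crude}), we can choose $C_2$ independently of $\gamma$ so that $\psi\ge C_1$ where $s\le d\le2s$. Then $U-\psi\le u\le U+\psi$ on $\partial I$. Also $\psi\le2C_2$ where $d\ge s$.

We have $\nabla\psi=\gamma\psi\nabla U$ and $\Delta\psi=\gamma\psi\Delta U+\gamma^2\psi|\nabla U|^2$. By (\ref{derivatives}) and (\ref{crude}), $|\nabla U|^2+|\Delta U|\le Ce^{2U}$. Since $\N(U)=0$, it follows that on $\{d\ge s\}$
$$\big|\N(U\pm\psi)-3e^{2U}(e^{\pm2\psi}-1)\big|\le C\gamma\,\psi e^{2U},$$
with $C$ independent of $\gamma$. As $\psi\le2C_2$, we also have $|e^{\pm2\psi}-1|\ge c\psi$. Fix $\gamma$ so small that this term dominates. Using $e^U\ge c$ and $s\ge\eps^\theta$, we get
$$\pm\N(U\pm\psi)\ge c\,\psi e^{2U}\ge c\,\eps^\theta\ge\eps^{1/4}\qquad\text{on }\{d\ge s\}.$$

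By (\ref{derivatives}), the functions $U\pm\psi$ are tame on $I$. Proposition \ref{maxprinciple} gives
$$|u_i-U(x_i)|\le\psi(x_i)+2\eps\le C\big(s/d(x_i)\big)^\gamma,\qquad i\in I .$$
Finally, $\tanh r_i=\rho_ie^{u_i}\le C\eps/d(x_i)$. So $u_i$ differs from $\log(r_i/\rho_i)$ by at most $C(\eps/d(x_i))^2$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $t>0$, and let $I$ be the set of all interior vertices of $P_n$. For large $n$, the function $U-t$ is tame on $I$, by (\ref{derivatives}) and the assumption $|P_n|\subset\{d\ge\eps_n^\theta\}$. Moreover,
$$\N(U-t)=3e^{2U}(e^{-2t}-1)\le-\eps_n^{1/4}.$$
At boundary vertices, $e^{u}\ge1/\eps_n\ge e^U$. Proposition \ref{maxprinciple}(2) gives $u\ge U-t-2\eps_n$.

For the upper bound, let $\Omega'$ be a smooth domain with compact closure in $\Omega$. For large $n$ it lies in the interior of $|P_n|$. In the proof of Theorem \ref{main}, the upper bounds on $u$ did not use the inclusion of the carrier in the domain. That inclusion entered only the bound $v_j\le Cd(y)$. So the upper bounds apply to $\Omega'$ with $s=\eps_n^\theta$, and give $u\le U_{\Omega'}+o(1)$ on compact subsets of $\Omega'$.

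Now let $t\to0$ and let $\Omega'$ exhaust $\Omega$. Then $u_i-U(x_i)\to0$ uniformly on compact sets. In particular $r_i\to0$ there, so the same holds with $\log(r_i/\rho_i)$ in place of $u_i$.
\end{proof}

\section{Appendix: Proof of Theorem \ref{comparison} under (B)}

For a tetrahedron $\{ijlm\}$ of tangent spheres we have $a_j=1+k_j$. Put
$$b_m=1+k_j+k_l-k_m,\qquad D=2a_ja_la_m-a_j-a_l-a_m .$$
Then $h_m=4b_m$, and $q=Q/4$ is given by
\begin{equation}\label{q}
q=4(k_j+k_l+k_jk_l)-b_m^2=(k_j+k_l+k_m-1)+k_jb_j+k_lb_l+k_mb_m .
\end{equation}
By (\ref{gram}) and Euler's formula for the area of a spherical triangle, the solid angle at $i$ is
\begin{equation}\label{alpha}
\alpha=2\arg\big(D+\sqrt{-1}\,\sqrt{\max(q,0)}\big)\in[0,2\pi].
\end{equation}
This formula also defines the extension to $q\le0$. Since
$$q+D^2=4(a_ja_l-1)(a_ja_m-1)(a_la_m-1),$$
the function $\alpha$ is continuous at every $k\ge0$ with at most one zero entry, and it is locally constant on $\{q\le0\}$ there. Where $q>0$, Lemma \ref{variation} with $W=1$ gives
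\begin{equation}\label{dalpha}
\frac{\partial\alpha}{\partial k_l}=-\frac{1}{|y_l|}\Big(H^\sigma_{jl}\tan\frac{\gamma_{jl}}2+H^\sigma_{ml}\tan\frac{\gamma_{ml}}2\Big).
\end{equation}
By (\ref{H}) and (\ref{q}), $H^\sigma_{jl}$ is an odd increasing function of $b_m$, and this function depends only on the face $\{ijl\}$. In particular, $\alpha$ is nonincreasing in $k_l$ wherever $b_j,b_m\ge0$.

\medskip\noindent\textbf{Proof of (1).}
For small $\delta$, every tetrahedron of $\bar k$ has $\bar b_j,\bar b_l,\bar b_m>0$ and $q>0$. It suffices to show that $\alpha(k)<\alpha(\bar k)$ for each tetrahedron on which $k\ne\bar k$.

If $b_m<0$, lower $k_m$ to $1+k_j+k_l$. This value exceeds $\bar k_m$. Meanwhile $b_j,b_l>0$, so $\alpha$ does not decrease. We may therefore assume $b_j,b_l,b_m\ge0$. These inequalities hold on the whole segment from $\bar k$ to $k$. By (\ref{dalpha}), $\alpha$ decreases along it, strictly near $\bar k$.

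\medskip\noindent\textbf{Proof of (2).}
If $i$ is a small sphere, then $k^0_j=\sqrt2-1$ for all $j$. So all $b_m$ are positive for $k\le\bar k$, and (\ref{dalpha}) gives the claim.

Let $i$ be a large sphere and put $\mu=1+\sqrt2$. The link of $i$ is a cuboctahedron with a vertex added in each square. Its $32$ triangles split into eight congruent groups. Each group consists of a \emph{central} triangle, with entries $(k_1,k_2,k_3)$, and the three adjacent \emph{side} triangles, with entries $(k_j,k_l,s_{jl})$. At $k^0$ we have $k_j=1$ and $s_{jl}=\mu$, and the sum $\Gamma$ of the four solid angles in a group is $\pi/2$.

Suppose that (2) fails along a sequence with $\delta\to0$. Since $k\notin\mathcal B$, we may assume that $k\to k^*$ with $0\le k^*\le k^0$ and $k^*\ne k^0$. We show that $\liminf\Gamma>\pi/2$ for every group on which $k^*\ne k^0$. On the other groups $\Gamma\to\pi/2$. This gives $K_i(k)<0$ eventually, a contradiction.

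\emph{Two vanishing entries.} Suppose that two entries of some triangle in the group tend to $0$. We may choose this triangle so that its third entry $x$ belongs to a large sphere, and then $x\le1+\delta$. Let $t\to0$ be the sum of the other two entries. By hypothesis $\delta\le t^{2/3}$, and $D=x-1+O(t)$. If $D\le0$, then $\alpha\ge\pi$. If $D>0$, then $x-1$ and $D$ are $O(t^{2/3})$, while $q\ge3t$ by (\ref{q}). So $\liminf\alpha\ge\pi$ in either case.

Otherwise the four angles are continuous at $k^*$, and we evaluate $\Gamma$ there. We drop the asterisk. Since $k_1,k_2,k_3\le1$, each side angle is nonincreasing in $s_{jl}$, strictly near $k^0$. It thus suffices to prove that $\Gamma>\pi/2$ when all $s_{jl}=\mu$ and $(k_1,k_2,k_3)\ne(1,1,1)$.

\emph{Case 1: $k_j+k_l\ge\frac34$ for all three pairs.} This is a convex subset of $[0,1]^3$ containing $(1,1,1)$. On it, the four tetrahedra are nondegenerate by (\ref{q}). At the face $\{ijl\}$ shared by the central and a side tetrahedron, the two values of $b$ add up to
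$$2(1+k_j+k_l)-k_m-\mu\ge\tfrac52-\mu>0 .$$
Hence $H_{jl}>0$. At the other faces through $i$ of the side tetrahedra, $b>0$. By (\ref{dalpha}), $\Gamma$ is strictly decreasing in $k_1,k_2,k_3$ on this set. So $\Gamma>\pi/2$.

\emph{Case 2: $k_1+k_2\le\frac34$, after relabeling.} The central angle is nonincreasing in each variable on $[0,1]^3$. To bound it from below, we may assume that $k_1+k_2=\frac34$. Put $t=k_1k_2\le\frac9{64}$.

If $k_3\le\frac25$, raise $k_3$ to $\frac25$. Then $q=1.1775+4t$ and $D=0.75+2.8t$. So $q>D^2$, and the central angle alone exceeds $\pi/2$.

If $k_3\ge\frac25$, raise $k_3$ to $1$. Then $q=2.4375+4t$ and $D=2.25+4t$. So $\sqrt q/D>\frac12$, and the central angle exceeds $2\arctan\frac12$. Now return to the original entries, and consider the two side triangles $(k_j,k_3,\mu)$ for $j=1,2$. Here $(k_j,k_3)\in[0,\frac34]\times[\frac25,1]$. At the four corners of this rectangle, the values of $\sqrt q/D$ are
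$$0.201\ldots,\qquad 0.270\ldots,\qquad 0.235\ldots,\qquad 0.187\ldots .$$
In each variable separately, $q$ is a concave quadratic and $D$ is affine. So $\sqrt q-0.18D$ is separately concave, and hence positive on the whole rectangle. Therefore
$$\Gamma>2\arctan\tfrac12+4\arctan0.18>1.63>\frac\pi2 .$$
This completes the proof. \qed

\end{document}
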